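\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{thm}

\def\A{\mathbb A}\def\P{\mathbb P}\def\Q{\mathbb Q}\def\R{\mathbb R}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cL{\mathcal L}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\sH{\mathscr H}\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\wt{\widetilde}\def\ol{\overline}\def\an{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Simultaneous toric reduction of morphisms of surfaces]{Simultaneous toric reduction of morphisms of surfaces via skeleta of Berkovich curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

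\begin{abstract}
Let $K$ be an algebraically closed field of characteristic $0$ with a non-trivial real valuation, of any residue characteristic. We prove that every finite morphism of $K$-surfaces is birational to the generic fibre of a finite morphism between proper, locally toric $K^\circ$-schemes. No alteration is made and no tameness is assumed. This extends to dimension two the simultaneous semistable reduction of morphisms of curves.

No birational change is needed if both surfaces are smooth and compatibly fibred over a curve, with fibres supported on simple normal crossings divisors.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about curves over a non-archimedean field rests on semistable reduction. In the language of Berkovich, it says that a smooth curve over an algebraically closed field contains a graph, called a skeleton, whose complement consists of open discs. Coleman \cite{Col} (see also \cite{Liu}) made this simultaneous: a finite morphism $f:Y\to X$ of smooth projective curves extends to a finite morphism of semistable models. The resulting skeleton of $f$ is the frame in which wild ramification is studied. Temkin \cite{TeMU} refined it so that $f$ becomes radial on the complementary discs. Baldassarri and Bojkovi\'c \cite{BB} then identified the radializing skeleta with those which control the radii of convergence of $f_*(\cO_Y,d)$.

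This paper constructs simultaneous models for surfaces. In residue characteristic zero they are supplied by Jung's method and toroidal geometry \cite{KKMS,AK}. In residue characteristic $p$ there are two difficulties.

The first is to find a good model of a single surface. The general theorems replace it by an alteration \cite{dJ,ALPT} or by a quasi-\'etale cover \cite{TeAlt}. Regular models over a discrete valuation ring exist by \cite{CP}, but their special fibres need not be reduced; see the discussion of this problem in \cite{LM}.

The second is to make the morphism finite. Improving the source destroys finiteness, and restoring finiteness creates new, wild, singularities. Some singularities must be allowed: finite morphisms between regular models need not exist, even for schemes of dimension two \cite{Abh,LL}. We show that toric singularities suffice.

A scheme over the valuation ring $K^\circ$ is \emph{locally toric} if it is, Zariski locally, \'etale over a normal affine toric $K^\circ$-scheme. For $K$ algebraically closed, its special fibre is then reduced. In relative dimension one, with smooth generic fibre, these are the strictly semistable curves. We prove the following (Theorem \ref{thm:main} and Corollary \ref{cor:birational}).

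\begin{thm*}
Let $K$ be an algebraically closed field of characteristic $0$ with a non-trivial real valuation. Let $f:Y\to X$ be a finite surjective morphism of normal proper $K$-surfaces. There exist a proper birational morphism $X'\to X$ and a proper locally toric $K^\circ$-scheme $\cX$ with generic fibre $X'$, such that the normalization of $\cX$ in the function field of $Y$ is also locally toric.

Suppose that $X$ and $Y$ are smooth, and that $X$ has a morphism onto $\P^1$ whose fibres in $X$ and in $Y$ have simple normal crossings support. Then one can take $X'=X$, and $\cX$ can be chosen to dominate any given model.
\end{thm*}

For $f$ the identity this is already a birational, toric form of semistable reduction for surfaces. For $f$ Galois it gives an equivariant model whose quotient has only toric singularities, however wild the action. We do not prove that the models are projective. Nor do we claim that $f$ becomes monomial in toric coordinates (compare \cite{Cut}), or radial in any sense.

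The proof treats $f$ as a family of morphisms of curves over the Berkovich line. Following de Jong, one would make the fibres semistable by a wild cover of the base. We keep the base and ask only that the \emph{total spaces} be toric. A formal fibre is then still a disc or an annulus, but over a field which need not contain the field of the base point. This is enough to enlarge skeleta as one does for curves. The first ingredient is an existence theorem for such models (Theorem \ref{thm:type2}).

\begin{thm*}
Let $k$ be algebraically closed of characteristic $0$ and spherically complete, with $|k^\times|=\R_{>0}$. Let $O\subset k(s)$ be the valuation ring of a point of type $2$. Every finite morphism of smooth projective curves over $k(s)$ extends to a finite morphism of proper $O$-models whose local rings are those of strictly semistable $k^\circ$-schemes.
\end{thm*}

The second ingredient is an interpolation: over a thin annulus of the base, any two simultaneous models can be joined by a third (Proposition \ref{prop:interpolation}). Spherical completeness then gives a global model, and a specialization argument returns to $K$.

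Several ideas come from the theory of local uniformization. The reduction to cyclic covers of degree $p$ follows Kuhlmann \cite{Ku2} and Temkin \cite{TeSt}. Our successive cuts are a geometric form of MacLane's key polynomials \cite{ML}. The passage from rank one to rank two is in the spirit of \cite{NS}. The bound on poles in Lemma \ref{lem:wild} is related to the optimal approximation property of additive polynomials \cite{DK}.

Section 2 studies toric models of curves and the skeleta of morphisms between them. Section 3 proves that they exist over a point of type $2$. Section 4 extends them over thin annuli and small discs of the base, and interpolates between them. The main theorem is proved in Section 5.

\section{Some properties of toric models of curves}

\subsection{Locally toric schemes}

\subsubsection{}
In this section $\kappa$ is an algebraically closed field of any characteristic, complete for a real valuation $v=-\log|\cdot|$, possibly trivial. For a valued field $L$ we write $L^\circ$, $L^{\circ\circ}$ and $\wt L$ for its valuation ring, maximal ideal and residue field.

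A \emph{monomial} is an element $ct^iu^j$ with $c\in\kappa^\times$ and $i,j\in\mathbb Z$. A \emph{monomial algebra} is an integrally closed $\kappa^\circ$-algebra generated by monomials, with fraction field $\kappa(t,u)$. A scheme is \emph{locally toric} if it is covered by open subschemes \'etale over finitely generated monomial algebras.

The normalization of an algebra with fraction field $\kappa(t,u)$, generated by finitely many monomials, is a finitely generated monomial algebra \cite[\S6]{Gub}. Normalization commutes with \'etale base change. Hence the normalized blow-up of a locally toric scheme along an ideal generated by finitely many monomials is locally toric.

\subsubsection{}
We use two finiteness theorems. First, an integral flat $\kappa^\circ$-scheme of finite type has finite normalization in any finite extension of its function field \cite[\S3.5]{TeSt}.

Second, a finitely generated Abhyankar valued extension of $\kappa$ is defectless \cite{Ku1}. In rank one, so is its completion $L$ \cite[\S6.3]{TeSt}. We call this \emph{stability}. It implies that finite extensions of $L$ have orthogonal bases, so the distance from an algebraic element to $L$ is attained.

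\subsection{Toric points and their tubes}

\subsubsection{}\label{sec:curves}
Let $O\subset E=\kappa(s)$ be the valuation ring of a point of type $2$ or $3$ of the line. We choose $s$ so that this point is monomial, with $v(s)=0$ in type $2$ and $v(s)\notin v(\kappa^\times)$ in type $3$. For trivially valued $\kappa$ we consider only $O=\kappa[s]_{(s)}$, which has type $3$.

Let $C$ be a regular projective integral curve over $E$, and $C^\an$ its analytification over $\widehat E$. A \emph{model} of $C$ is the normalization of a separated flat $O$-scheme of finite type birational to $C$. It is \emph{proper} if that scheme is proper. Its \emph{vertices} are the type $2$ points of $C^\an$ given by the components of the special fibre. The \emph{tube} $T_\xi\subset C^\an$ of a closed point $\xi$ of the special fibre is the set of points with centre $\xi$.

We use the following standard facts (see \cite{Duc}).
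\begin{itemize}
\item The ring $\cO_\xi$ consists of the rational functions bounded by $1$ on $T_\xi$.
\item The tubes of a proper model are the connected components of the complement of its vertices. One proper model dominates another exactly when it has all the vertices of the other.
\item The vertices of the normalization in a finite cover are the preimages of the vertices.
\item Call \emph{graph} a finite union of closed segments with ends of type $2$. Images and preimages of graphs under finite morphisms are graphs.
\end{itemize}

\subsubsection{}
Let $\tau\in\R$. Let $I$ be an interval $[\gamma_0,\gamma_1]$ with $\gamma_0<\gamma_1$, or $[\gamma_0,\infty)$, with ends in $v(\kappa^\times)+\Q\tau$. Write $A_I$ for the algebra generated by the monomials $ct^iu^j$ such that $v(c)+i\tau+j\gamma\ge0$ for all $\gamma\in I$.

\begin{defn}
A closed point $\xi$ of the special fibre of a model is \emph{toric}, with \emph{chart} $(t,u)$, if the following hold for some $\tau$ and $I$.
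\begin{enumerate}
\item The ring $\cO_\xi$ is a localization of an \'etale $A_I$-algebra, and the non-invertible monomials of $A_I$ vanish at $\xi$.
\item In type $2$, $\tau=0$. In type $3$, $s$ is a unit times $ct^e$, where $v(c)+e\tau=v(s)$.
\end{enumerate}
A model is \emph{toric} if all closed points of its special fibre are toric.
\end{defn}

Let $L$ be the unramified extension, with residue field that of $\xi$, of the completion of $\kappa(t)$ at the monomial point $v(t)=\tau$. An \'etale morphism with trivial residue extension identifies henselizations, and therefore tubes. So $u$ identifies $T_\xi$ with the open annulus $\gamma_0<v(u)<\gamma_1$, or the open disc $v(u)>\gamma_0$, over $L$. This identification preserves completed residue fields over $\kappa$. It need not be linear over $E$.

The \emph{line} of the chart is the set of points of $T_\xi$ which are monomial in $u$. The \emph{skeleton} of $T_\xi$ is this line for an annulus, and is empty for a disc. The components of its complement in $T_\xi$ are the \emph{hanging discs}. The \emph{exit path} of a point of a hanging disc is the closed path to the boundary of that disc.

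\subsubsection{}\label{sec:orbits}
Suppose a model is locally \'etale over monomial algebras, up to localization. In type $3$ suppose also that $s$ is a monomial times a unit. Then the model is toric.

Indeed, at a point on the boundary of the open orbit of a component, a change of basis of the monomials gives an algebra $A_I$. Now consider a point of the open orbit. In type $2$ the model is smooth over $\kappa^\circ$ there. Take $t$ lifting a separating element of the residue field, and $u$ lifting a uniformizer of the special fibre. In type $3$, choose a basis $(t,w)$ of the monomials such that $w$ is a unit, and take $u=w-w_0$ for a suitable constant $w_0$.

\subsection{Cuts}

\subsubsection{}\label{sec:cut}
Let $\xi$ be toric, and let $\gamma\in v(\kappa^\times)+\Q\tau$ be interior to $I$. Choose $n>0$, a monomial $m_0$ in $t$ of valuation $n\gamma_0$, and a monomial $m$ in $s$ of valuation $n(\gamma-\gamma_0)$. Put $h=u^n/m_0$.

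The \emph{cut} at $\gamma$ is the normalized blow-up of $(h,m)$ on a small neighbourhood of $\xi$. Away from $\xi$, the function $h$ is locally a unit or a multiple of $m$. So the cut extends by the identity to the whole model. It subdivides $I$ at $\gamma$ and adds one vertex, on the line of the chart. All points above $\xi$ are toric by \ref{sec:orbits}.

A graph $\Gamma$ is \emph{adapted} to a tube $T$ if it contains the skeleton of $T$, and the exit path of each of its points in a hanging disc of $T$.

\begin{lemma}\label{lem:cuts}
Let $\Gamma$ be adapted to the tube $T$ of a toric point. There is a finite set $W\subset\Gamma\cap T$ of type $2$ points, containing the ends and branch points of $\Gamma$ in $T$, with the following property.

Let $V\supset W$ be a finite set of type $2$ points of $\Gamma\cap T$. Order it so that each point comes after the other points of $V$ on its exit path. Then these points can be made vertices, one at a time and in this order, by cuts.
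\end{lemma}

\begin{proof}
We first reach one type $2$ point $\eta\in T$. If $T$ is an annulus, cut at $v(u(\eta))$. Then $\eta$ is a vertex or lies in a tube which is a disc.

In a disc, stability gives a smallest closed disc containing $\eta$ with centre $a\in L$. We may change the chart so that $a=0$. In type $3$, subtract from $u$ a Laurent polynomial in $t$ close to $a$. In type $2$, scale $u$ so that $\gamma_0=0$. Then $\cO_\xi/(u^n,c)=L^\circ[u]/(u^n,c)$ for all $n$ and all non-zero $c\in\kappa^{\circ\circ}$. Hence $a$ is approximated, on each closed subdisc, by elements of $\kappa^{\circ\circ}\cO_\xi$, and we subtract one of them.

Cut at this closed disc. Either $\eta$ is the new vertex, or it lies in a residue class without $L$-rational points. In the second case the integer
\[
[\wt L:\wt E]\cdot[v(L^\times):v(E^\times)]
\]
attached to its tube strictly increases. This integer is bounded: $L\subset\sH(\eta)$, the field $\wt{\sH(\eta)}$ is finitely generated over $\wt E$, and $v(E^\times)$ has finite index in $v(\sH(\eta)^\times)$. So the process stops. It uses only points on the path from $\eta$ to the skeleton or boundary of $T$.

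Apply this to the ends of $\Gamma$ in turn, and let $W$ be the set of vertices created. Call a segment $(\zeta,\zeta']$ \emph{straight} if the branch at $\zeta$ containing it is a disc which is the tube of a toric point, and the segment lies on the line of a chart of that point. We have divided the part of $\Gamma\cap T$ off the skeleton into straight segments. Subsegments of straight segments with ends of type $2$ are straight.

Now add the points of $V$ in the given order. A point on the skeleton of $T$ is added by a cut. Any other point is the end of a straight segment issuing from a vertex already present, and the corresponding branch contains no vertex yet. A tube determines its local ring, so this point too is added by a cut.
\end{proof}

\subsection{Toric skeleta of a morphism}

Let $f_i:C_i\to C_0$, for $0\le i\le \ell$, be finite morphisms of curves as in \ref{sec:curves}, with $f_0$ the identity.

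\begin{defn}
A proper model of $C_0$ is \emph{jointly toric} if its normalization in each $C_i$ is toric. A cut of such a model is \emph{simple} if, at each point of each normalization, it induces a succession of cuts on the line of a single chart.
\end{defn}

\begin{prop}\label{prop:joint}
Suppose that $C_0$ has a proper toric model $\cC$. Suppose that each $C_i$ has finitely many affine toric models such that every point of $C_i^\an$ has a centre on one of them.
\begin{enumerate}
\item Every proper model of $C_0$ is dominated by a jointly toric model obtained from $\cC$ by cuts. Finitely many given rigid points of the $C_i^\an$ can be made to lie in tubes which are arbitrarily small discs.
\item Any two jointly toric models are dominated by a third, which is obtained from each of them by simple cuts.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma \ref{lem:cuts} we may cut the affine models until none of their tubes contains a preimage of a vertex of $\cC$. Then $f_i$ maps each of their tubes into a tube of $\cC$.

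It also maps hanging discs into hanging discs. Indeed, an invertible function on an open disc is a constant times a function with residue $1$. So no point of such a disc maps to a type $2$ point on the skeleton of an annulus.

Inside a disc, the exit path of $x$ consists of the points where every function is at least as large as at $x$. Hence $f_i$ maps exit paths into exit paths, preserving their order. It does so injectively, since its fibres are finite.

Choose a graph $\Gamma\subset C_0^\an$ whose intersection with each connected component is connected. We require it to contain the vertices and skeleta of $\cC$, and the images of those of the affine models. Then $\Gamma$ is adapted to the tubes of $\cC$, and $f_i^{-1}(\Gamma)$ to those of the affine models. These graphs meet only finitely many tubes.

Let $V\subset\Gamma$ be a finite set of type $2$ points which contains the images of all the vertices just mentioned, and of all the sets $W$ of Lemma \ref{lem:cuts}. That lemma gives a model with vertex set $V$, obtained from $\cC$ by cuts. A tube of its normalization in $C_i$ is a component of $C_i^\an\setminus f_i^{-1}(V)$. It lies in a tube of one of the affine models, so by the same lemma it is the tube of a toric point. Thus our model is jointly toric.

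We may enlarge $\Gamma$ and $V$ to include the vertices of any given model. We may also let $\Gamma$ run arbitrarily close to the image of a given rigid point, and put in $V$ the boundary of the component of $C_0^\an\setminus\Gamma$ containing that image. This gives the last assertion.

(2) Carry out this construction for each of the two models, using its own normalizations as the affine models. Choose $\Gamma$ and $V$ large enough for both. Starting from either model, add the points of $V$ so that each comes after those on its exit path. The preimages are then added in an order allowed by Lemma \ref{lem:cuts}.

Suppose $\eta$ is being added and $f_i(\eta')=\eta$. The other points of $f_i^{-1}(V)$ on the exit path of $\eta'$, if it has one, are already vertices. So in an annulus of the current model all preimages of $\eta$ lie on the skeleton. In a disc there is at most one preimage. The cut is therefore simple.
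\end{proof}

For $O=\kappa[s]_{(s)}$ the hypotheses always hold. By resolution of surfaces \cite{Lip}, each $C_i$ has a proper regular model whose special fibre has simple normal crossings support, and such a model is toric. We can also arrange that the closures of finitely many closed points of $C_i$ are given by $u=0$ in charts of discs. Points of type $2$ require more work.

\section{Curves over a point of type 2}

From now on $k$ is algebraically closed of characteristic $0$ and spherically complete, with $|k^\times|=\R_{>0}$. Finite-dimensional normed $k$-vector spaces are then spherically complete.

\subsection{Smooth charts}

\subsubsection{}
Let $x$ be a point of the analytification of a smooth $k$-surface, such that $\wt{\sH(x)}$ has transcendence degree $1$ over $\wt k$. Finite extensions of $\sH(x)$ correspond to connected finite \'etale covers of the germ at $x$ \cite[Theorem 3.4.1]{Ber}. By Krasner's lemma these covers are again germs of algebraic surfaces.

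A \emph{smooth chart} at $x$ is a rational domain $V\ni x$ of an affinoid neighbourhood of $x$, such that the reduction of $V$ is smooth and $x$ reduces to the generic point of a curve. A small rational domain is defined by rational functions. So a small smooth chart comes from a smooth affine $k^\circ$-scheme birational to the surface.

Section 2 applies to this scheme, with $s$ any function which is non-constant on that curve. Thus $x$ lies in a tube which is an open unit disc over a field $L$, and has type $1$ or $4$ there.

\subsubsection{}
A \emph{disc around $x$} is a closed disc $D=D(a,\rho)\ni x$ in such a tube, with $a\in L$ and $0<\rho<1$. Write $\cO(D)=L\langle T\rangle$. The cut at $D$ shows that $D$ is the intersection of a filtered family of smooth charts, whose functions are dense in $\cO(D)$. The point $x$ reduces to a closed point $\delta$ of $\Spec\wt L[T]$. The residue class of $\delta$ is the tube of $x$ in these new charts, so the construction can be repeated.

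\begin{lemma}\label{lem:small}
If $x$ has a smooth chart, then every neighbourhood of $x$ contains a disc around $x$ and a smooth chart. Moreover, $\wt{\sH(x)}$ is the union of the residue fields of the points $\delta$.
\end{lemma}

\begin{proof}
Suppose the tube contains no smallest disc around $x$. By stability, the intersection of the discs around $x$ in it contains no rigid point other than possibly $x$. Hence it is $\{x\}$.

Otherwise take the smallest disc. Then $\delta$ has degree greater than $1$, and we repeat in its residue class. If this never stops, the degrees of the points $\delta$ over $\wt L$ are unbounded. The intersection of the discs then contains no rigid point, and is again $\{x\}$.

Compactness gives the first assertion. For the second, a function with absolute value $1$ at $x$ has no zero on a small chart. It is therefore a unit of the smooth model.
\end{proof}

\begin{lemma}\label{lem:unramified}
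Let $x'\mapsto x$ be a finite \'etale cover of germs, with $\sH(x')/\sH(x)$ unramified. If $x$ has a smooth chart, so does $x'$. The converse holds if the cover is Galois.
\end{lemma}

\begin{proof}
Take a small chart $V$ at $x$. By Lemma \ref{lem:small}, the minimal polynomial of a generator of the residue extension lifts to a monic polynomial over $\cO(V)^\circ$ with invertible discriminant. It defines a cover of $V$ with smooth reduction. This agrees with the given cover near $x$, hence over a smaller chart.

Conversely, let $\Pi$ be the Galois group. Choose $s$ downstairs, with transcendental residue at $x$. Then $\Pi$ acts on the fibre of $s$ near $x'$. This fibre is locally a tree, and $x'$ is an end of it. So $\Pi$ preserves the germ of the path issuing from $x'$. Being finite, it fixes that germ pointwise. It therefore preserves every small disc $D$ around $x'$.

Thus $\Pi$ acts on the ring $R$ of functions which are analytic near $D$ in the surface and bounded by $1$ on $D$. It acts on the quotient $\wt L[T]$ of $R$, fixing $\delta$. For small $D$ it acts faithfully on the residue field $F$ of $\delta$.

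Choose $\theta\in R$ whose value in $F$ has trace $1$. Let $t_1\in R$ lift a separating element of $F^\Pi$ over $\wt k$. By Hilbert's Theorem 90 the cotangent line at $\delta$ has an invariant generator; let $t_2\in R$ lift it. The invariant functions $\sum_{\sigma\in\Pi}\sigma(\theta t_j)$, for $j=1,2$, have the same two properties. So they define a morphism from the smooth model of a chart to $\A^2$ which is \'etale at $\delta$.

They descend to an \'etale morphism of germs $x\mapsto x_0\in\A^{2,\an}$. The field $\sH(x')$ is unramified over $\sH(x_0)$, and hence so is $\sH(x)$. The unit bidisc is a smooth chart at $x_0$. Now apply the first part.
\end{proof}

\subsection{Covers of degree $p$}

\begin{lemma}\label{lem:wild}
Suppose $\wt k$ has characteristic $p>0$. Let $x'\mapsto x$ be a cyclic \'etale cover of germs, of degree $p$. If $x$ has a smooth chart, so does $x'$.
\end{lemma}

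\begin{proof}
Over a small chart the cover is $Z^p=g$, where $g$ is invertible and so has constant absolute value. All discs below lie in this chart. Scale $Z$ so that $|g|=|p|^{-p/(p-1)}$; distinct roots are then at distance $1$. Put $P(e)=e^p-g$. We consider only $e$ with $|e|^p\le|g|$. For these,
\begin{equation}\label{eq:P}
P(e+h)=P(e)+h^p+\sum_{0<j<p}\epsilon_jh^j,\qquad \epsilon_j=\binom pj e^{p-j},\quad|\epsilon_j|\le1.
\end{equation}
Assume that $x'$ has no smooth chart.

\smallskip
\emph{Step 1. Two invariants of a disc.}
Let $D$ be a disc around $x$, with maximal point $\eta$. By stability, some $e\in\sH(\eta)$ minimizes $\max(1,|P(e)|)$. We may take $e\in L(T)$. Write $e=e_0+e_1$, with $e_0\in\cO(D)$ and $e_1$ the sum of the principal parts in $D$. The normalized reduction of a non-zero $e_1$ is not a polynomial. Since $P(e_0)\in\cO(D)$, formula \eqref{eq:P} forces $|e_1|^p\le\max(1,|P(e)|)$. So the minimum is attained in $\cO(D)$. We call such an $e$ \emph{optimal} on $D$.

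If the minimum is $1$, then $Z-e$ generates an \'etale cover of the smooth model of a chart, after approximating $e$. This is excluded. So $P(e)=c^pG$ with $|c|>1$ and $\|G\|=1$. By optimality, the reduction $Q\in\wt L[T]$ of $G$ is not a $p$-th power.

The function $W=(Z-e)/c$ generates a model of the cover with special fibre $W^p+Q=0$. This is smooth wherever the differential $dQ$, taken over $\wt k$, does not vanish. Hence the order of vanishing $m$ of $dQ$ at $\delta$ is at least $1$.

Let $\mu$ be the largest order of $Q-q^p$, for $q$ in the completed local ring at $\delta$. Expand $Q$ in a uniformizer $u$ over a coefficient field containing $\wt k$. Then $\mu$ is the degree of the first term $\beta u^\mu$ which is not a $p$-th power. So
\[
m=\mu\quad\text{if }p\mid\mu,\qquad m=\mu-1\quad\text{if }p\nmid\mu.
\]
Choose $D$ and $e$ so that $(m,\mu)$ is lexicographically minimal.

\smallskip
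\emph{Step 2. Smaller discs.}
We change notation: the residue class of $\delta$ is now the open unit disc over $L$, with coordinate $u$. After adding to $e$ an element of $cL^\circ[u]$, we have
\[
G=\sum b_ju^j\in L^\circ[[u]],\qquad |b_j|<1\ \ (j<\mu),\qquad \wt b_\mu=\beta.
\]
Put
\[
\Phi(h)=P(e+ch)/c^p=G+h^p+\sum_{0<j<p}k_jh^j.
\]
The coefficients of the series $k_j$ have absolute value at most $|c|^{j-p}$.

Let $D'=D(a,\rho)$ be a disc around $x$ in this tube. Translating $u$ by $a$ does not change the residues of the $b_j$, so we may take $a=0$. Write an optimal element on $D'$ as $e+ch$, and put $\theta=\|\Phi(h)\|_{D'}>|c|^{-p}$. Split $h=h'+h''$, where $h'$ consists of the terms whose coefficients lie in $L^{\circ\circ}$. The series $\Phi(h')$ has coefficients in $L^\circ$, with the same residues as those of $G$.

Suppose $\|h''\|^p>\theta$. By \eqref{eq:P}, the dominant part of $\Phi(h')$ on $D'$ is that of $-h''^p$. This is a $p$-th power, and its coefficients have absolute value at least $1$. It must then involve a term of degree at least $\mu$. The term of degree $\mu$ strictly dominates all later ones, and it is not a $p$-th power. This is a contradiction. So $e+ch'$ is also optimal.

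It follows that the corresponding polynomial $Q'$ has degree at most $\mu$, with equality exactly when $\theta=\rho^\mu$. Therefore $dQ'$ has a non-zero coefficient of degree at most $m$. (If $p\nmid\mu=\deg Q'$, take $\partial Q'/\partial T$.) Let $\delta'$, $m'$, $\mu'$ be the data of $D'$. We obtain $m'\deg\delta'\le m$.

Minimality now gives $\deg\delta'=1$, $m'=m$ and $\mu'\ge\mu$. Since $\delta'$ is rational, $\mu'\le\deg Q'$. Thus for every such $D'$,
\begin{equation}\label{eq:stationary}
\delta'\in\wt L,\qquad\mu'=\mu,\qquad\theta=\rho^\mu>|c|^{-p}.
\end{equation}
In particular, the infimum $r$ of the radii $\rho$ is not attained, and $r^\mu\ge|c|^{-p}$.

\smallskip
\emph{Step 3. Truncation.}
Choose $\rho_0\in(r,1)$ with
\begin{equation}\label{eq:rho0}
\max(\rho_0,|p|)\,\rho_0^\mu<r^\mu.
\end{equation}
Translate $u$ so that $x\in D(0,\rho_0)$. Replace $e$ by the element $e+ch'$ of Step 2, so that $\|G\|=\rho_0^\mu$ on this disc. On any subdisc, $\|\Phi(h)\|\le\rho_0^\mu$ then implies $\|h\|\le\rho_0^{\mu/p}$.

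For such $h$, the following changes alter $\Phi(h)$ by less than $r^\mu$: dropping the terms of $G$ of degree greater than $\mu$, replacing each $k_j$ by its constant term, and slightly perturbing the coefficients.

The field $L$ is the completed function field of a smooth proper $k$-curve $B$ with good reduction, obtained by lifting the curve $\wt B$ with function field $\wt L$. So up to this error we can replace $\Phi$ by
\[
\Phi_0(h)=\sum_{j\le\mu}b_ju^j+h^p+\sum_{0<j<p}k_jh^j,\qquad b_j,k_j\in k(B).
\]

Let $\partial$ be differentiation with respect to a function on $B$ lifting a separating element of $\wt L$. It does not increase norms. Put $b^*=\mu b_\mu$ if $p\nmid\mu$, and $b^*=\partial b_\mu$ if $p\mid\mu$. In both cases $|b^*|=1$.

Choose an effective divisor $\Delta$ on $B$, of degree greater than twice the genus, and write $H_n=H^0(B,n\Delta)$. The unit ball of $H_n$ reduces onto $\wt H_n=H^0(\wt B,n\wt\Delta)$. For $\Delta$ large there is a positive multiple $M$ of $p$ such that
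\[
b_j,\ k_j,\ 1/b^*\in H_M,\qquad \partial H_n\subset H_{n+M}\quad\text{for all }n.
\]
Put $N=4pM$ and $w=(\mu N+M)/p$, and define
\[
\cL_n=\bigoplus_{j\ge0}H_{n-jN}\,u^j,\qquad \wt\cL_n=\bigoplus_{j\ge0}\wt H_{n-jN}\,T^j.
\]
These spaces are finite-dimensional, and $\cL_n\cL_{n'}\subset\cL_{n+n'}$. The space $\cL_n$ is invariant under $u\mapsto\lambda u+a$, for $\lambda\in k^\times$ and $a\in H_N$.

\smallskip
\emph{Step 4. A smallest radius.}
Call $\rho\le\rho_0$ \emph{feasible} if there are $a\in H_N$ and $h\in\cL_w$, with $\deg h<\mu/p$, such that
\[
x\in D(a,\rho),\qquad\|\Phi(h)\|_{D(a,\rho)}\le\rho^\mu.
\]
The radius $\rho_0$ is feasible, with $a=h=0$. Let feasible radii $\rho_i$, with data $(a_i,h_i)$, decrease to the infimum $\rho$ of all feasible radii.

The discs $D(a_i,\rho_i)$ are nested. Since $H_N$ is spherically complete, they have a common centre $a\in H_N$. On $D(a,\rho)$, formula \eqref{eq:P} gives $\|h_j-h_i\|\le\rho_i^{\mu/p}$ for $j\ge i$. So there is $h\in\cL_w$, of degree less than $\mu/p$, with $\|h-h_i\|\le\rho_i^{\mu/p}$ for all $i$. By \eqref{eq:P} again, $\|\Phi(h)\|\le\rho_i^\mu$ for all $i$. Thus $\rho$ is feasible. In particular $\rho>r$.

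\smallskip
\emph{Step 5. A still smaller radius.}
Take $\sigma\in k$ with $|\sigma|^p=\rho$, and put $T=(u-a)/\sigma^p$. By \eqref{eq:stationary}, the element $e+ch$ is optimal on $D(a,\rho)$. The reduction $Q$ of $\Phi(h)/\sigma^{p\mu}$ can be computed from $\Phi_0$, so it has degree $\mu$ and leading coefficient $\beta$. Hence \eqref{eq:stationary} gives
\begin{equation}\label{eq:Q}
Q=\beta(T-\delta)^\mu+q^p,\qquad\deg q<\mu/p,
\end{equation}
where $\delta\in\wt L$ now denotes the reduction of $x$ in this disc. We bound the poles of $\delta$ and $q$.

Let $\nabla=\partial/\partial u$ if $p\nmid\mu$. If $p\mid\mu$, let $\nabla=\partial+(\partial a)\,\partial/\partial u$, which kills $T$. In both cases \eqref{eq:Q} shows that $\nabla\Phi_0(h)/(b^*\sigma^{pm})$ reduces to $(T-\delta)^m$. Write
\[
\Phi_0(h)=b_\mu u^\mu+h^p+\Psi,\qquad\Psi\in\cL_{\mu N-2M}.
\]
The bound on $\Psi$ follows from $N=4pM$ and $(p-1)w\le\mu N-3M$. It gives $\nabla\Psi/b^*\in\cL_{mN}$.

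The other terms of $\nabla\Phi_0(h)/b^*$ are $u^m$, the term $ph^{p-1}\nabla h/b^*$, and, when $p\mid\mu$, the term $\mu b_\mu u^{\mu-1}\partial a/b^*$. The last two have norm less than $\rho^m$, by \eqref{eq:rho0}. Therefore $(T-\delta)^m\in\wt\cL_{mN}$. Its constant term shows that $\delta^m\in\wt H_{mN}$. Since $m\ge1$, we get $\delta\in\wt H_N$.

Next, $\Phi_0(h)\in\cL_{pw}$. So \eqref{eq:Q} gives $q^p\in\wt\cL_{pw}$, that is, $q\in\wt\cL_w$. Choose lifts $\hat\delta$ and $\hat q$ with the same bounds on poles and degree, and put
\[
a_1=a+\sigma^p\hat\delta\in H_N,\qquad h_1=h-\sigma^\mu\hat q(T)\in\cL_w.
\]
Then $\Phi(h_1)/\sigma^{p\mu}$ reduces to $\beta(T-\delta)^\mu$, and $|u-a_1|<\rho$ at $x$. In the expansion of $\Phi(h_1)$ at $a_1$, the coefficient of degree $j$ has absolute value at most $\rho^{\mu-j}$, with strict inequality for $j<\mu$. So every radius slightly less than $\rho$ is feasible. This contradicts Step 4.
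\end{proof}

\subsection{Existence of jointly toric models}

\begin{thm}\label{thm:type2}
Let $\kappa=k$, and let $O$ have type $2$. Then the hypotheses of Proposition \ref{prop:joint} hold. In particular, every proper model of $C_0$ is dominated by a jointly toric one.
\end{thm}

\begin{proof}
Let $C$ be one of the curves. We first show that each $x\in C^\an$ of type $1$ or $4$, viewed as a point of a surface, has a smooth chart.

Choose a rational function $t$ with $|t(x)|<1$ such that $(s,t)$ is \'etale at $x$. The unit bidisc is a smooth chart at the image $x_0$ of $x$. Let $F$ be the inertia field in a Galois closure of $\sH(x)/\sH(x_0)$. The value group is divisible, so the inertia group is a $p$-group, and is trivial in residue characteristic $0$. Thus $F\sH(x)/F$ is a tower of cyclic extensions of degree $p$. Also $F\sH(x)/\sH(x)$ is Galois and unramified. Apply Lemma \ref{lem:unramified}, then Lemma \ref{lem:wild} repeatedly, and then the converse in Lemma \ref{lem:unramified}.

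A small smooth chart at $x$ gives, by localization, an affine toric model on which $x$ has a centre. This covers every valuation of $E(C)$ extending $O$ whose associated point of $C^\an$ is $x$.

The remaining valuations correspond to a type $2$ point $\eta$, alone or together with a branch at $\eta$. It suffices to treat the second case, in which the valuation ring $R$ has rank two. Choose $t\in R$ lifting a separating element of its residue field. Choose $u\in R$ lifting a uniformizer of the branch in $\wt{\sH(\eta)}$.

The ring $R\cap k(t,u)$ is a localization of $\bigcup_{\varepsilon>0}A_{[0,\varepsilon]}$. Its extension $R$ has the same value group, has separable residue extension, and is defectless by stability. So $R$ is a localization of an \'etale algebra over it. This algebra descends to some $A_{[0,\varepsilon]}$, and gives an affine toric model on which $R$ has a centre.

The Riemann--Zariski space is quasi-compact, so finitely many of these models suffice. Finally, apply Proposition \ref{prop:joint} to a finite morphism $C_0\to\P^1_E$, starting from $\P^1_O$. This gives a proper toric model of $C_0$.
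\end{proof}

\section{Extension over annuli and discs}

\subsection{Admissible models}

\subsubsection{}
Let $X$ be a normal proper integral $k$-surface with a surjective morphism to $\P^1$. Let $X_i\to X$, for $0\le i\le\ell$, be finite surjective morphisms from normal integral surfaces, with $X_0=X$. Write $C_i$ for their generic fibres over $E=k(s)$.

We assume that the $X_i$ are \emph{toric along the fibres}. This means that over the local ring of each closed point of $\P^1$ they are toric models in the sense of Section 2, for the trivial valuation on $k$. We also fix a proper flat $k^\circ$-model $\cX^0$ of $X$.

\begin{defn}
Let $S$ be a semistable model of $\P^1$, or an open subscheme or a localization of one. An \emph{admissible model} over $S$ is a proper normal integral $S$-scheme such that:
\begin{enumerate}
\item it coincides with $X$ over $S\otimes k$, and dominates $\cX^0$;
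\item its normalizations in the $X_i$ are locally toric, up to localization.
\end{enumerate}
It is \emph{monomial} if, in addition, the toric charts can be chosen so that $s$ is a monomial times a unit.
\end{defn}

By \ref{sec:orbits}, an admissible model over the valuation ring of a type $2$ point is the same as a jointly toric model dominating $\cX^0$.

\subsubsection{}
For a closed interval $J$, let $S_J$ be the spectrum of the algebra generated by the $cs^j$ such that $v(c)+j\alpha\ge0$ for all $\alpha\in J$. It is the standard model of the annulus or disc $v(s)\in J$. Its \emph{origin} is the node, or the closed point where $s$ vanishes.

Normalized base change along $S_{J'}\to S_J$ adjoins monomials in each chart. So it takes monomial admissible models to monomial admissible models.

The local rings at the origins have as their union a valuation ring $O$ of $E$, in each of the following situations.
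\begin{enumerate}
\item[(A)] $J=[0,\varepsilon]$, with $\varepsilon\to0$.
\item[(B)] $J=[\lambda,\infty)$, with $\lambda\to\infty$.
\item[(C)] We work over a complete algebraically closed subfield $\kappa$ in place of $k$, and $J$ shrinks to a real number outside $v(\kappa^\times)$.
\end{enumerate}
In (C), $O$ has type $3$. In (A) and (B) it has rank two, and we define models over it as in \ref{sec:curves}.

\begin{lemma}\label{lem:spread}
Let $\cC$ be a proper model of $C_0$ over $O$. Suppose it dominates $\cX^0$ and, in case \emph{(B)}, coincides with $X$ over $k[s]_{(s)}$. Suppose that the local rings of its normalizations $\cC_i$ at closed points are localizations of \'etale algebras over monomial algebras, with $s$ a monomial times a unit.

Then $\cC$ is induced by a monomial admissible model over the local ring of some $S_J$ at its origin.
\end{lemma}

\begin{proof}
The model comes from a proper scheme over one of these local rings. This scheme coincides with $X$ outside finitely many fibres, which disappear as $J$ shrinks. Let $\cC_{i,J}$ be the normalizations in $X_i$ of its base changes. Their limit is $\cC_i$.

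Let $\xi\in\cC_i$ be closed. Its chart descends to an \'etale algebra $B$ over a finitely generated monomial algebra. We take $B$ so large that $s$ is a monomial times a unit of $B$, and that $B$ contains generators of an affine neighbourhood of the image of $\xi$ at one finite level. The normalization $B_J$ of $B[\cO(S_J)]$ is again \'etale over a finitely generated monomial algebra.

For $J$ small, $B$ lies in the local ring of $\cC_{i,J}$ at the image of $\xi$. That local ring and the corresponding localization of $B_J$ then contain each other. So $\cC_{i,J}$ has the required form near the image of $\xi$, and this persists as $J$ shrinks. Finitely many such neighbourhoods cover $\cC_i$, and therefore cover some $\cC_{i,J}$.
\end{proof}

\subsection{Valuations of rank two}

\begin{prop}\label{prop:extension}\hfill
\begin{enumerate}
\item[(A)] Every admissible model over the Gauss point $v(s)=0$ extends to a monomial admissible model over the local ring of some $S_{[0,\varepsilon]}$ at its origin.
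\item[(B)] There is a monomial admissible model over the local ring of some $S_{[\lambda,\infty)}$ at its origin.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\varpi=s$ in case (A). In case (B), let $\varpi$ be a non-zero element of $k^{\circ\circ}$. Let $\fp$ be the maximal ideal of $O^1=O[1/\varpi]$, and $\ol O=O/\fp$. In case (A), $O^1$ is the ring of the Gauss point and $\ol O=\wt k[s]_{(s)}$. In case (B), $O^1=k[s]_{(s)}$ and $\ol O=k^\circ$.

In both cases we are given a jointly toric model over $O^1$; in (B) it is $X$ itself. Let $Z_i$ be the reduced special fibres of its normalizations. They are curves over the fraction field of $\ol O$, with regular components crossing at nodes. We construct an extension over $O$ to which Lemma \ref{lem:spread} applies.

\smallskip
\emph{Step 1. Local rings of an extension.}
By Nagata's compactification theorem there is a proper extension $\cC$ over $O$ which dominates $\cX^0$. Let $\ol Z_i$ be the closure of $Z_i$ in $\cC_i$. Let $R$ be a local ring of $\cC_i$ at a closed point, $\fq$ the radical of $\fp R[1/\varpi]$, and $\ol R$ the corresponding local ring of $\ol Z_i$.

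Since $\varpi\fp=\fp$ and $R$ is normal, $\fq\subset R$. Therefore
\begin{equation}\label{eq:square}
R=R[1/\varpi]\times_{\ol R[1/\varpi]}\ol R,
\end{equation}
and $\fq$ lies in the Jacobson radical of $R[1/\varpi]$. It also follows that $\ol R$ is integrally closed in $\ol R[1/\varpi]$. Hence $\ol Z_i$ is the normalization of $\ol Z_0$ in $Z_i$. Its functions are the tuples of functions, on the normal models of the components, which agree at the nodes.

\smallskip
\emph{Step 2. Choice of the extension.}
A finitely generated ideal of $\ol R$ containing a power of $\varpi$ has finitely generated preimage in $R$. This preimage is invertible wherever the ideal is. So blow-ups of such ideals on $\ol Z_0$, even locally defined ones, lift to $\cC$ and change nothing over $O^1$.

After one such blow-up, the closures of the nodes on the normalized components of $\ol Z_0$ are normal and disjoint. Then $\ol Z_0$ is obtained by gluing these components along them. From now on we can blow up one component without changing the others. Indeed, a power of the ideal is generated, along the closure of a node, by an element of $\ol O$. Near the point in question, we extend it by that element to the other component.

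In this way we make the model of each component regular with simple normal crossings in case (A), and strictly semistable in case (B).

In (B) this can be done by a blow-up, as follows. Take an ideal whose blow-up dominates a strictly semistable model. Push its divisor forward to a subdivision of that model, by contracting the components off the skeleton. The negative of this divisor is relatively nef, and is positive on the exceptional components of that semistable model. Omitting the exceptional components of degree zero leaves a subdivision on which it is relatively ample.

Call a point $z\in Z_i$ \emph{special} if it is a node or, in case (B), a singular point of $X_i$. Fix a chart $(t,u)$ of the $O^1$-model at each special point. In case (A), choose $t$ so that its residue is a uniformizer at every place of the residue field of $z$ above $\ol O$.

Now apply Proposition \ref{prop:joint}(1) to the components in case (A), and simultaneous semistable reduction \cite{Col,Liu} in case (B). Both refinements are successions of cuts, so they lift to $\cC$. We obtain an extension such that the models of all components of all $Z_i$ are toric, respectively strictly semistable. Moreover, the special points lie in tubes which are discs, as small as we wish.

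\smallskip
\emph{Step 3. Charts.}
Let $\xi$ be a closed point of $\ol Z_i$, with $R$ and $\ol R$ as above. We find a monomial algebra $A^1\to R[1/\varpi]$ with the following properties. The map is \'etale up to localization, and the reduced special fibre of $A^1$ over $O^1$ has a subalgebra $\ol A$, generated by monomials, over which $\ol R$ is \'etale up to localization. We also check that $s$ is a monomial times a unit of $R$.

First suppose that a special point $z$ specializes to $\xi$. Take for $A^1$ the chosen chart at $z$. As the tubes are small, it is \'etale at every point of $Z_i$ specializing to $\xi$.

In case (A), consider a branch at $z$. Its tube is a small concentric disc in a chart $(t_1,u_1)$ in which $z$ is given by $u_1=0$. On this disc, $t$ is a unit times $t_1$. The monomial which is a coordinate on the branch is a unit times $t_1^ju_1$, for some $j$. So these two monomials form a chart of the branch.

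In case (B), the monomial coordinate of a branch is injective on the small disc, so a constant multiple of it is a coordinate of the model. The unit relating $s$ to a monomial has constant absolute value on these discs. In both cases we obtain $\ol A$ by gluing the algebras of the branches.

Now suppose that no special point specializes to $\xi$. In case (A), take a chart $\ol A=A_I$ of $\ol Z_i$ at $\xi$, and lift $t,u$ to $R[1/\varpi]$. Let $A^1$ be $k^\circ[t^{\pm1},u]$ or $k^\circ[t^{\pm1},u^{\pm1}]$, according as $I$ is unbounded or bounded. The map is \'etale because it is so on the special fibre. By \eqref{eq:square}, $s$ is a power of $t$ times a unit.

In case (B), take a chart $\ol A=k^\circ[u]$ or $k^\circ[u,c/u]$ at $\xi$, and lift $u$. The ring $\ol R[1/\varpi]$ is principal. So the invertible ideal $\fq$ has a generator $t$. Put $A^1=\ol A[1/\varpi][t]$. We have $s=gt^e$ with $g$ a unit of $R[1/\varpi]$. The image of $g$ is invertible on a disc or an annulus, so it is a monomial in $u$ times a unit of $\ol R$.

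In every case, let $A$ be the preimage of $\ol A$ in $A^1$. It is a monomial algebra. It maps to $R$, and it is a fibre product of the same form as \eqref{eq:square}. Over a fibre product of rings in which one arrow is surjective, compatible \'etale algebras over the two factors have \'etale fibre product \cite{Fer,TT}. Applying this on an affine neighbourhood of $\xi$, we see that $R$ is a localization of an \'etale $A$-algebra. Lemma \ref{lem:spread} finishes the proof.
\end{proof}

\subsection{Interpolation of models}

For a bounded interval $J$, a \emph{family over $J$} is a monomial admissible model over a neighbourhood of the special fibre of $S_J$. It induces a family over each subinterval. It also induces an admissible model over the monomial point $v(s)=\alpha$, for each $\alpha\in J$. We call this its \emph{value} at $\alpha$.

\begin{prop}\label{prop:interpolation}
Let $\cP$ and $\cP'$ be families over $J$. There exist $\alpha_0<\dots<\alpha_n$ in $J$, and families over the intervals $[\alpha_{j-1},\alpha_j]$, whose values agree at the common ends. They can be chosen so that the value at $\alpha_0$ is that of $\cP$, and the value at $\alpha_n$ is that of $\cP'$.
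\end{prop}

\begin{proof}
All the data are defined over a complete algebraically closed subfield $\kappa$ with countable value group. It suffices to argue over $\kappa$ and extend scalars.

Choose a number in $J$ outside $v(\kappa^\times)$, and let $O$ be the corresponding ring of type $3$. By \ref{sec:orbits}, $\cP$ and $\cP'$ induce jointly toric models over $O$. By Proposition \ref{prop:joint}(2), these are joined by a chain of simple cuts and their inverses.

Consider one of these cuts, given by an ideal $(h,m)$ as in \ref{sec:cut}. At a point of a normalization above its centre, choose a chart in which it induces cuts along the line. The ideal becomes invertible after these cuts. So the function $\min(v(h),v(m))$ is locally constant off the line. On the line it is concave and piecewise affine, and each piece is the valuation of a monomial.

It is therefore the minimum of the valuations of finitely many monomials of the chart. Let $\mathfrak a$ be the ideal they generate. Then $\mathfrak a$ and $(h,m)$ become equal after the cuts, so they have the same integral closure.

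By Lemma \ref{lem:spread} we may shrink $J$ so that all models of the chain come from families over $J$. We may also assume that the cuts, these charts and these equalities of integral closures are defined over $J$. Then $v(m)$ is a positive affine function on $J$.

Let $\alpha$ be interior to $J$, and let $N$ be a large integer. Choose a monomial $g$ in $s$ whose valuation at $\alpha'$ is $N(\alpha'-\alpha)$. Let $\alpha^+>\alpha$ be the point where $v(g)=v(m)$. It tends to $\alpha$ as $N$ grows. Over $[\alpha,\alpha^+]$ the function $g$ is regular and divides $m$.

Take the family before the cut, over $[\alpha,\alpha^+]$, and form the normalized blow-up of
\[
(h,g)=(h,m)+(g).
\]
This ideal is invertible wherever $h$ is a unit or a multiple of $m$. So the blow-up extends by the identity, as the cut does.

In each of the charts above, it induces the normalized blow-up of $\mathfrak a+(g)$. This is a monomial ideal, because $s$ is a monomial times a unit. Thus we obtain a family over $[\alpha,\alpha^+]$. At $\alpha$ the function $g$ is a unit, so its value is that of the family before the cut. At $\alpha^+$ the function $g/m$ is a unit, so its value is that of the family after the cut.

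The same construction with $-N$ in place of $N$ passes through the cut in the opposite direction. Do this for the successive links of the chain, on short disjoint intervals in increasing order. Fill the gaps with the families of the chain.
\end{proof}

\section{Simultaneous toric reduction}

We can now assemble the local models.

\begin{thm}\label{thm:main}
Let $K$ be an algebraically closed field of characteristic $0$ with a non-trivial real valuation. Let $X$ be a normal proper integral $K$-surface with a surjective morphism to $\P^1$. Let $X_i\to X$, for $0\le i\le\ell$, be finite surjective morphisms from normal integral surfaces, with $X_0=X$. Assume that all $X_i$ are toric along the fibres.

Then every proper flat $K^\circ$-model $\cX^0$ of $X$ is dominated by a proper model $\cX$, with the same generic fibre, such that $\cX$ and its normalizations in all the $X_i$ are locally toric. These normalizations are finite over $\cX$.
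\end{thm}

\begin{proof}
We first treat $K=k$.

\smallskip
\emph{Gluing.}
Let $\cB$ be a semistable model of $\P^1$. Suppose that an admissible model is given over the local ring of each closed point of its special fibre. Suppose that these models agree over the generic points of the components.

Spread them out to open neighbourhoods, and keep finitely many which cover $\cB$. They all coincide with $X$ over the generic fibre. So they disagree over only finitely many closed points. Delete each of these points from all but one of the open sets containing it. The models then glue to an admissible model over $\cB$.

The same argument applies over the local ring of a closed point of a model dominated by $\cB$. There it uses only the closed points of $\cB$ above that point.

\smallskip
\emph{Good discs.}
Let $D\subset\P^{1,\an}$ be an open disc with boundary point $b$. It corresponds to a closed point of the smooth model of $\P^1$ with vertex $b$. Call $D$ \emph{good} if every admissible model over $b$ extends to an admissible model over the local ring of this closed point.

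Admissible models over $b$ exist by Theorem \ref{thm:type2}. By gluing on $\P^1_{k^\circ}$, it therefore suffices to show that every open disc is good.

Suppose one is not. Choose a maximal chain of discs inside it which are not good, and a coordinate $s$ in which they are bounded.

\smallskip
\emph{The chain has no smallest member.}
Suppose that $D$ is one, and take an admissible model over its boundary. By Proposition \ref{prop:extension}(A), it extends over a thin annulus along the boundary of $D$. After thinning the annulus, this gives an admissible model over the maximal point of the closed disc $D'\subset D$ which the annulus surrounds.

Every residue class of $D'$ is good, by maximality of the chain. So this model extends over all of them. Gluing shows that $D$ is good, a contradiction.

\smallskip
\emph{The intersection of the chain.}
By spherical completeness, the intersection is a closed disc or a $k$-point. After a translation it is $\{|s|\le r\}$, with $r\ge0$.

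If $r>0$, choose an admissible model over its maximal point. It extends over all residue classes of the closed disc, since these are good. By Proposition \ref{prop:extension}(A), applied to a constant multiple of $1/s$, it also extends monomially over an annulus just outside the disc. If $r=0$, use instead the model of Proposition \ref{prop:extension}(B).

In both cases we obtain compatible admissible models $\cP'$ over a disc of some radius $r_1>r$. They induce a family over each closed annulus inside $r<|s|<r_1$.

Let $D$ be a member of the chain of radius less than $r_1$. Take any admissible model over its boundary. Extend it inwards over a thin annulus by Proposition \ref{prop:extension}(A), and call the extension $\cP$. On a closed subannulus both $\cP$ and $\cP'$ induce families. Proposition \ref{prop:interpolation} passes from the first to the second.

Use $\cP$ outside these interpolating annuli, and $\cP'$ inside them. Gluing gives an extension over the closed point corresponding to $D$. So $D$ is good, again a contradiction. This proves the theorem over $k$.

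\smallskip
\emph{Specialization.}
For general $K$, choose an extension $k$ as in Section 3. The hypothesis on the fibres persists over $k$, because almost all fibres are smooth. We obtain finite morphisms $\cX_i\to\cX$ of locally toric schemes, and a proper morphism $\cX\to\cX^0\otimes k^\circ$.

Flat schemes of finite type over a valuation ring are finitely presented. So these schemes and morphisms descend to a finitely generated $K^\circ$-subalgebra $\Lambda\subset k^\circ$. So do finitely many \'etale charts covering them, and the identifications with the $X_i$ over $\Lambda\otimes K$. We may assume that the target of each chart is generated over $\Lambda$ by monomials with coefficients in $(\Lambda\otimes K)^\times$, and is a monoid algebra over $\Lambda\otimes K$.

An algebraically closed non-trivially valued field is existentially closed in every valued extension \cite{Rob}. Hence there is a $K^\circ$-homomorphism $\Lambda\to K^\circ$. Make this base change, remove the torsion and normalize.

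The targets of the charts become finitely generated monomial algebras over $K^\circ$. In particular the normalizations are finite. We obtain proper locally toric models of the $X_i$, finite over the model of $X$, which dominates $\cX^0$. Being normal, they are its normalizations in the $X_i$.
\end{proof}

A smooth surface whose fibres have simple normal crossings support is toric along the fibres. So the second part of the theorem in the introduction is proved. The first part is the following corollary.

\begin{cor}\label{cor:birational}
Let $K$ be as in Theorem \ref{thm:main}, and let $X$ be a proper integral $K$-surface. Let $F_1,\dots,F_\ell$ be finite extensions of $K(X)$. There is a proper locally toric $K^\circ$-scheme $\cX$, whose generic fibre maps birationally onto $X$, such that the normalization of $\cX$ in every $F_i$ is locally toric and finite over $\cX$.
\end{cor}

\begin{proof}
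After a birational modification, $X$ is normal and has a morphism onto $\P^1$. Let $X_i$ be its normalization in $F_i$. Since $K$ has characteristic $0$, all these surfaces are smooth over $\P^1$ outside finitely many points.

Over the local ring of each of these points, apply Proposition \ref{prop:joint}(1) with the trivial valuation on $K$. The resulting modification of $X$ and all its normalizations are toric along the fibres. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{cor}
Let $G$ be a finite group of $K$-automorphisms of the function field $F$ of a $K$-surface. There is a proper locally toric $K^\circ$-scheme $\cY$ with function field $F$, on which $G$ acts, such that $\cY/G$ is a locally toric scheme.
\end{cor}

\begin{proof}
Apply Corollary \ref{cor:birational} to $F/F^G$, and let $\cY$ be the normalization of $\cX$ in $F$. Since $\cX$ is normal, $\cY/G=\cX$.
\end{proof}

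\begin{thebibliography}{99}

\bibitem{Abh} S. Abhyankar. Simultaneous resolution for algebraic surfaces. \emph{Amer. J. Math.} 78: 761--790, 1956.

\bibitem{AK} D. Abramovich, K. Karu. Weak semistable reduction in characteristic 0. \emph{Invent. Math.} 139: 241--273, 2000.

\bibitem{ALPT} K. Adiprasito, G. Liu, I. Pak, M. Temkin. Log smoothness and polystability over valuation rings. arXiv:1806.09168.

\bibitem{BB} F. Baldassarri, V. Bojkovi\'c. Metric uniformization of morphisms of Berkovich curves via $p$-adic differential equations. arXiv preprint, 2019.

\bibitem{Ber} V. Berkovich. \'Etale cohomology for non-Archimedean analytic spaces. \emph{Publ. Math. IHES} 78: 5--161, 1993.

\bibitem{Col} R. Coleman. Stable maps of curves. \emph{Documenta Math.}, Extra Volume Kato: 217--225, 2003.

\bibitem{CP} V. Cossart, O. Piltant. Resolution of singularities of arithmetical threefolds. \emph{J. Algebra} 529: 268--535, 2019.

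\bibitem{Cut} S. D. Cutkosky. Counterexamples to local monomialization in positive characteristic. \emph{Math. Ann.} 362: 321--334, 2015.

\bibitem{DK} L. van den Dries, F.-V. Kuhlmann. Images of additive polynomials in $\mathbb F_q((t))$ have the optimal approximation property. \emph{Canad. Math. Bull.} 45: 71--79, 2002.

\bibitem{Duc} A. Ducros. \emph{La structure des courbes analytiques}. Book manuscript.

\bibitem{Fer} D. Ferrand. Conducteur, descente et pincement. \emph{Bull. Soc. Math. France} 131: 553--585, 2003.

\bibitem{Gub} W. Gubler. A guide to tropicalizations. \emph{Contemp. Math.} 589: 125--189, 2013.

\bibitem{dJ} A. J. de Jong. Smoothness, semi-stability and alterations. \emph{Publ. Math. IHES} 83: 51--93, 1996.

\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat. \emph{Toroidal embeddings I}. Lecture Notes in Math. 339, Springer, 1973.

\bibitem{Ku1} F.-V. Kuhlmann. Elimination of ramification I: the generalized stability theorem. \emph{Trans. Amer. Math. Soc.} 362: 5697--5727, 2010.

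\bibitem{Ku2} F.-V. Kuhlmann. Elimination of ramification II: Henselian rationality. \emph{Israel J. Math.} 234: 927--958, 2019.

\bibitem{LM} C. Liedtke, Y. Matsumoto. Good reduction of K3 surfaces. \emph{Compos. Math.} 154: 1--35, 2018.

\bibitem{Lip} J. Lipman. Desingularization of two-dimensional schemes. \emph{Ann. of Math.} 107: 151--207, 1978.

\bibitem{Liu} Q. Liu. Stable reduction of finite covers of curves. \emph{Compos. Math.} 142: 101--118, 2006.

\bibitem{LL} Q. Liu, D. Lorenzini. Models of curves and finite covers. \emph{Compos. Math.} 118: 61--102, 1999.

\bibitem{ML} S. MacLane. A construction for absolute values in polynomial rings. \emph{Trans. Amer. Math. Soc.} 40: 363--395, 1936.

\bibitem{NS} J. Novacoski, M. Spivakovsky. Reduction of local uniformization to the rank one case. In \emph{Valuation theory in interaction}, 404--431, Eur. Math. Soc., 2014.

\bibitem{Rob} A. Robinson. \emph{Complete theories}. North-Holland, 1956.

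\bibitem{TeSt} M. Temkin. Stable modification of relative curves. \emph{J. Algebraic Geom.} 19: 603--677, 2010.

\bibitem{TeAlt} M. Temkin. Altered local uniformization of Berkovich spaces. \emph{Israel J. Math.} 221: 585--603, 2017.

\bibitem{TeMU} M. Temkin. Metric uniformization of morphisms of Berkovich curves. \emph{Adv. Math.} 317: 438--472, 2017.

\bibitem{TT} M. Temkin, I. Tyomkin. Ferrand pushouts for algebraic spaces. \emph{Eur. J. Math.} 2: 960--983, 2016.

\end{thebibliography}
\end{document}
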